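\documentclass[12pt,draftcls,onecolumn]{IEEEtran}
\usepackage{cite}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newcommand{\pE}{\tilde{\mathbb E}}
\newcommand{\Prob}{\mathbb P}
\newcommand{\av}[1]{\langle #1\rangle}
\allowdisplaybreaks

\begin{document}
\title{Community Detection against an Adversary: Exact Recovery under the General Semirandom Block Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a semirandom block model, a random graph with planted communities is edited by an adversary before it is observed. The sharp exact recovery threshold against a monotone adversary was known for models with one edge rate inside communities and one across them. This paper determines it for any fixed number $k$ of communities, arbitrary proportions, and arbitrary rates at logarithmic degree. More generally, the adversary may be allowed to add edges, delete edges, do both, or do neither, separately for each pair of communities. It is shown that exact recovery is governed by a combinatorial identifiability condition and an explicit Chernoff--Hellinger exponent. The threshold is attained in polynomial time by a single semidefinite program. In particular, semidefinite programming attains the Abbe--Sandon threshold of the general stochastic block model. The same argument colors the semirandom $k$-colorable graphs of Blum and Spencer whenever the edge probability exceeds $(1+\epsilon)\frac{k}{2}\frac{\log n}{n}$. This halves the previous bound and matches the known hardness result.
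\end{abstract}

\section{Introduction}

Recovering a hidden partition from a random graph is a common problem of statistics, computer science and information theory~\cite{Holland,AbbeSurvey}. Its standard formulation is the stochastic block model (SBM), in which the probability of an edge depends only on the communities of its endpoints. Exact recovery, the subject of this paper, asks for the entire partition with probability tending to one. Its phase transition was found for two symmetric communities in~\cite{ABH,MNS}, and for the general SBM by Abbe and Sandon~\cite{AS}.

An algorithm tuned to the SBM may rely on regularities that real networks lack. Semirandom models, introduced by Blum and Spencer~\cite{BS} and developed by Feige and Kilian~\cite{FK}, test for this by letting an adversary edit the graph. The best known example is the \emph{monotone} adversary, which adds edges inside communities and deletes edges between them. These edits look helpful, but they can destroy information.

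Sharp results against this adversary concern the planted partition model, which has one rate inside communities and one across them. Hajek {\em et al.}~\cite{HWX} and Agarwal {\em et al.}~\cite{ABKK} showed that a semidefinite program (SDP) attains the threshold for equal community sizes, and Perry and Wein~\cite{PW} treated unequal sizes. These programs withstand monotone edits, so the threshold does not move. Perry and Wein also showed by example that it does move in the general SBM. To our knowledge, its location has remained unknown. Even without an adversary, it has been open whether an SDP attains the threshold of the general SBM~\cite{Moitra,GH}. Gaudio and Harmon~\cite{GH} showed that the standard SDP can fail for two equal communities of different densities.

A gap also remains in the original model of Blum and Spencer, where the task is to color a semirandom $k$-colorable graph. For fixed $k$, Feige and Kilian~\cite{FK} gave an algorithm for edge probability $(1+\epsilon)k\frac{\log n}{n}$. Coja-Oghlan~\cite{CO} extended it to growing $k$ and proved hardness at $(1-\epsilon)\frac k2\frac{\log n}{n}$.

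Several other works address different metrics or regimes. Moitra {\em et al.}~\cite{MPW} proved that a monotone adversary shifts the threshold for correlated recovery. Fei and Chen~\cite{FC} and Liu and Moitra~\cite{LM} obtained robust optimal error rates for planted partitions. Guo {\em et al.}~\cite{GFL} studied SDP with logarithmically many communities.

Our starting point is the analysis of side information by Saad and Nosratinia~\cite{SN}, which builds on~\cite{ABH}. It reduces exact recovery to a test at one node, where a difference of edge counts is compared with an offset of order $\log n$. The converse finds, by exponential tilting, a node that defeats the test within a set of $n/\log^3 n$ nodes. Achievability runs the test after a partial recovery step. We show that this reduction survives an adversary, provided that the test is imposed as a constraint on the candidate partition.

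\section{System Model and Contributions}\label{sec:model}

Fix $k\ge2$ and a probability vector $\pi$ with positive entries. The labels $x_v\in[k]$ of the $n$ nodes are independent with law $\pi$, and $C_i=\{v:x_v=i\}$. Each pair of labels has a fixed interval of rates
\[
I_{ij}=I_{ji}=[a_{ij},b_{ij}],\qquad 0\le a_{ij}\le b_{ij}\le\infty,\quad a_{ij}<\infty .
\]
Let $p=\frac{\log n}{n}$. Each pair of distinct nodes receives an independent uniform variable $U_{uv}\in[0,1]$. These define two adjacency matrices with zero diagonal,
\[
A^-_{uv}=\mathbf 1\{U_{uv}\le a_{x_ux_v}p\},\qquad A^+_{uv}=\mathbf 1\{U_{uv}\le b_{x_ux_v}p\}.
\]
The adversary sees $x$ and $U$ and chooses, possibly at random, any graph $A$ with $A^-\le A\le A^+$ entrywise. The estimator knows $\pi$ and the intervals, observes $A$, and must output the unordered partition $\{C_1,\ldots,C_k\}$.

The SBM with rate matrix $Q$ is the case $I_{ij}=\{Q_{ij}\}$. The monotone adversary is the case $I_{ii}=[Q_{ii},\infty]$ and $I_{ij}=[0,Q_{ij}]$ for $i\ne j$.

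Two labelings are compared through \emph{cells}: the cell $(i,s)\in[k]^2$ stands for the nodes labeled $i$ by the first and $s$ by the second. A permutation $\rho$ of $[k]$ is identified with its set of cells $(l,\rho(l))$. A \emph{coupling} is a nonnegative $k\times k$ matrix whose row sums and column sums both equal $\pi$.

\begin{definition}\label{def:ident}
Cells $(i,s)$ and $(j,t)$, not necessarily distinct, are \emph{compatible} if $I_{ij}\cap I_{st}\neq\emptyset$. A set of cells is compatible if every two of its members, distinct or not, are compatible. The model is \emph{identifiable} if every coupling with compatible support is supported on a permutation. A \emph{symmetry} is a compatible permutation $\rho$ with $\pi_{\rho(l)}=\pi_l$ for all $l$.
\end{definition}

The identity is always a symmetry. For $\theta\in[0,1]$ let
\[
g_\theta(\mu,\nu)=\theta\mu+(1-\theta)\nu-\mu^\theta\nu^{1-\theta},
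\]
where $\mu^\theta\nu^{1-\theta}$ is read as $0$ for every $\theta$ if $\mu\nu=0$.

\begin{definition}\label{def:D}
A \emph{triple} $\tau=(\rho,i,s)$ consists of a symmetry $\rho$ and a cell $(i,s)\notin\rho$. For each $l$, let $\mu_l\in I_{il}$ and $\nu_l\in I_{s\rho(l)}$ be the closest points of these two intervals. If the intervals meet, both equal their smallest common point. Define
\begin{equation}\label{eq:D}
D_\tau\triangleq\max_{\theta\in[0,1]}\sum_{l=1}^k\pi_l\,g_\theta(\mu_l,\nu_l),\qquad D\triangleq\min_\tau D_\tau .
\end{equation}
\end{definition}

The contributions are the following.
\begin{itemize}
\item If the model is not identifiable or $D<1$, exact recovery is impossible (Theorem~\ref{th:conv}). If it is identifiable and $D>1$, one SDP of size $n^{O(k^2)}$ recovers the partition against every adversary (Theorem~\ref{th:ach}). The boundary case $D=1$ is not decided here.
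\item With no adversary, this SDP attains the threshold of~\cite{AS} (Corollary~\ref{cor:sbm}).
\item For the monotone adversary the threshold simplifies (Corollary~\ref{cor:mono}). With two assortative communities, the adversary leaves the exponent unchanged if the proportions differ. It strictly lowers the exponent if the proportions are equal and the densities differ.
\item For fixed $k\ge3$, semirandom $k$-colorable graphs can be colored in polynomial time at edge probability $\alpha p$ for every $\alpha>k/2$ (Theorem~\ref{th:col}). This closes the gap between~\cite{FK} and~\cite{CO}.
\end{itemize}

\begin{remark}
Two difficulties arise that are absent from~\cite{SN}. First, degrees are unbounded, so a small set of misclassified nodes can carry most of the edges of a given node. A local vote after partial recovery is therefore unsafe. Second, the adversary can hide which community is which. This is why~\eqref{eq:D} ranges over symmetries that need not preserve the rates.
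\end{remark}

To illustrate, take two equal communities with internal rates $4$ and $16$ and cross rate $1$. Without an adversary the exponent is at least $2.5$. Against a monotone adversary it is $0.5$, and exact recovery is impossible.

\section{General Adversary}\label{sec:general}

All asymptotics are for $n\to\infty$ with the model fixed. With high probability (w.h.p.),
\begin{equation}\label{eq:sizes}
\big||C_l|-\pi_ln\big|\le n^{2/3}\quad\text{for all }l .
\end{equation}

\subsection{Necessary Conditions}

\begin{theorem}\label{th:conv}
If the model is not identifiable, or if $D<1$, there is an adversary against which every estimator fails with probability at least $\frac12-o(1)$.
\end{theorem}

\begin{IEEEproof}
In each case we construct two adversaries such that the success probabilities of any estimator sum to at most $1+o(1)$. Choosing between them with a fair coin proves the theorem.

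{\bf Non-identifiable models:} Take a coupling with compatible support that is not supported on a permutation. Draw pairs $(x_v,x'_v)$ independently from it, and join $u$ and $v$ when
\[
U_{uv}\le p\max\{a_{x_ux_v},a_{x'_ux'_v}\}.
\]
By compatibility the maximum lies in $I_{x_ux_v}\cap I_{x'_ux'_v}$. An adversary can thus produce this graph when the true labels are $x$, by sampling $x'$ given $x$. Another can produce it when the true labels are $x'$. Some row or column of the coupling has two positive entries, so w.h.p.\ $x$ and $x'$ induce different partitions. An estimator then returns at most one of them.

{\bf The case $D<1$:} Take $\tau=(\rho,i,s)$ with $D_\tau<1$, and let $j=\rho^{-1}(s)$, so $j\ne i$.

\begin{lemma}\label{le:profile}
There are integers $d_l=d_l(n)$ such that, whenever $n_l=(\pi_l+o(1))n$, both
\[
\prod_l\Prob\big(\mathrm{Bin}(n_l,\mu_lp)=d_l\big)\quad\text{and}\quad\prod_l\Prob\big(\mathrm{Bin}(n_l,\nu_lp)=d_l\big)
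\]
are at least $n^{-D_\tau-o(1)}$.
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:profile}.
\end{IEEEproof}

Let $x$ have independent entries with law $\pi$, and let $C_l$ be its classes. In the first experiment the true labels are $x$. In the second they are $\rho(x)$, which has the same law. The \emph{background graph} joins $u$ and $v$ when
\[
U_{uv}\le p\max\{a_{x_ux_v},a_{\rho(x_u)\rho(x_v)}\}.
\]
It is permitted in both experiments because $\rho$ is compatible.

Let $H$ consist of the first $h=\lfloor n/\log^3n\rfloor$ nodes. In the first experiment, call $v\in H$ \emph{eligible} if $x_v=i$ and, for every $l$, exactly $d_l$ nodes $u\in C_l\setminus H$ satisfy $U_{uv}\le\mu_lp$. The adversary picks an eligible $v$ uniformly, if there is one, and makes exactly these nodes its neighbors outside $H$. All other pairs follow the background graph. This is permitted since $\mu_l\in I_{il}$. The second adversary does the same with $(j,\nu)$ in place of $(i,\mu)$. This is permitted since $v$ then has true label $s$ and $\nu_l\in I_{s\rho(l)}$.

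Condition on labels outside $H$ with class sizes $(\pi_l+o(1))n$. In either experiment the nodes of $H$ are eligible independently, with a common probability $q\ge n^{-D_\tau-o(1)}$. Hence their number $N$ is binomial with mean $hq\to\infty$.

Consider the alternative law in which $v$ is first drawn uniformly from $H$ and $(x,U)$ is then conditioned on $v$ being eligible. Its density with respect to the actual law of $(x,U,v)$ is $N/(hq)$. Since $\mathbb E|N/(hq)-1|\le(hq)^{-1/2}$, the two laws differ by $o(1)$ in total variation.

Under the alternative law, the other labels and the graph on the other nodes have the background distribution. Independently of them, the neighbors of $v$ in $C_l\setminus H$ form independent uniform subsets of size $d_l$. The node $v$ has a neighbor in $H$ with probability $O(hp)=o(1)$. This description is the same in both experiments. Thus the two laws of $(v,(x_u)_{u\ne v},A)$ differ by $o(1)$, while $v$ belongs with $C_i$ in one and with $C_j$ in the other. The two success probabilities therefore sum to at most $1+o(1)$.
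\end{IEEEproof}

\subsection{Sufficient Conditions}

Assume $D>1$. We first record two properties of $A^\pm$. Let $d_l^\pm(v)=\sum_{u\in C_l}A^\pm_{uv}$. For a triple $\tau$, let $L=\{l:\mu_l\ne\nu_l\}$, and let $e_l\in\{+,-\}$ be the sign of $\mu_l-\nu_l$. The next lemma gives a local test for the least favorable rates, in the spirit of Huber~\cite{Huber}.

\begin{lemma}\label{le:test}
For every triple $\tau=(\rho,i,s)$ there are constants $w_l$ of sign $e_l$, $\kappa\in\mathbb R$ and $\epsilon>0$ such that w.h.p.
\begin{align}
\sum_{l\in L}w_l\,d_l^{-e_l}(v)&\ge(\kappa+\epsilon)\log n&&\text{for all }v\in C_i,\label{eq:T1}\\
\sum_{l\in L}w_l\,d_{\rho(l)}^{\,e_l}(v)&\le\kappa\log n&&\text{for all }v\in C_s.\label{eq:T2}
\end{align}
Every count appearing here corresponds to a finite rate.
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:test}.
\end{IEEEproof}

Next, an adjacency matrix with independent edges of probability $O(p)$ is w.h.p.\ within $O(\sqrt{\log n})$ of its mean in operator norm~\cite[Theorem 5.2]{LR}. Put $\lambda=\log^{2/3}n$ and let $J$ be an all-one matrix. Applying this result to one block at a time gives, w.h.p.,
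\begin{equation}\label{eq:spec}
\|A^-_{C_i\times C_j}-a_{ij}pJ\|\le\lambda,\qquad \|A^+_{C_i\times C_j}-b_{ij}pJ\|\le\lambda\ \ \text{if }b_{ij}<\infty .
\end{equation}

The algorithm looks for a labeling together with two graphs that enclose $A$ and satisfy~\eqref{eq:T2} and~\eqref{eq:spec} for that labeling. Searching for a well-behaved substitute for corrupted data is an idea from robust estimation~\cite{HL,KSS,CG}. We relax the search by the lifting method of~\cite{SA,LS}.

Let $z_{vs}$ be the function on $[k]^n$ indicating that node $v$ has label $s$. A \emph{monomial} is a product of such functions. A \emph{pseudo-expectation} is a linear functional $\pE$ on the span of the monomials of degree at most $k^2+2$, such that $\pE[1]=1$ and $\pE[m]\ge0$ for each such monomial $m$. Its \emph{partition matrix} is
\[
X_{uv}=\sum_s\pE[z_{us}z_{vs}].
\]
Table~\ref{tab:sdp} gives the program, which has size $n^{O(k^2)}$.

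\begin{table}[t]
\caption{Semidefinite program for exact recovery.}\label{tab:sdp}
\centering
\begin{tabular}{|p{6in}|}
\hline
Find a pseudo-expectation $\pE$ and, for each monomial $m$ of degree at most $k^2$, two $nk\times nk$ matrices $B^-,B^+$ satisfying the following. Here $\av f=\pE[mf]$ and $Z_{us,vt}=\av{z_{us}z_{vt}}$.\\[3pt]
(C1) $Z\succeq0$.\\[3pt]
(C2) $\big|\sum_v\av{z_{vs}}-\pi_sn\av1\big|\le n^{2/3}\av1$ for all $s$.\\[3pt]
(C3) $0\le B^-_{us,vt}\le A_{uv}Z_{us,vt}\le B^+_{us,vt}\le Z_{us,vt}$ for all $u,v,s,t$.\\[3pt]
(C4) For all $s,t$ and each $(B,\alpha)\in\{(B^-,a_{st}),(B^+,b_{st})\}$ with $\alpha<\infty$,
\[
\begin{pmatrix}\lambda\,\mathrm{diag}(\av{z_{us}})_u&\Delta\\ \Delta^{\mathsf T}&\lambda\,\mathrm{diag}(\av{z_{vt}})_v\end{pmatrix}\succeq0,\qquad\Delta_{uv}=B_{us,vt}-\alpha pZ_{us,vt}.
\]
(C5) For every triple $(\rho,i,s)$, with its constants from Lemma~\ref{le:test}, and every node $v$,
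\[
\sum_{l\in L}w_l\sum_uB^{e_l}_{vs,u\rho(l)}\le\kappa\av{z_{vs}}\log n .
\]
Output the partition matrix $X$.\\
\hline
\end{tabular}
\end{table}

\begin{theorem}\label{th:ach}
Suppose that the model is identifiable and $D>1$. Then w.h.p.\ the following holds simultaneously for all $A$ with $A^-\le A\le A^+$. The program in Table~\ref{tab:sdp} is feasible, and every feasible point has $X_{uv}=\mathbf 1\{x_u=x_v\}$ for all $u,v$.
\end{theorem}

\begin{IEEEproof}
Assume~\eqref{eq:sizes}--\eqref{eq:spec}. The rest of the argument is deterministic. Evaluation at $x$, with $B^\pm_{us,vt}=A^\pm_{uv}Z_{us,vt}$, is feasible: (C1) and (C3) are immediate, and (C2), (C4), (C5) follow from~\eqref{eq:sizes}, \eqref{eq:spec}, \eqref{eq:T2}, respectively.

Now fix any feasible point. For a cell $c=(i,s)$ and a permutation $\rho$ define
\begin{equation}\label{eq:M}
M_c=\frac1n\sum_{v\in C_i}z_{vs},\qquad R_\rho=\sum_{c\notin\rho}M_c .
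\end{equation}
Thus $R_\rho$ is the fraction of nodes misclassified relative to $\rho$. Let $\eta=\lambda/\log n=o(1)$.

\begin{lemma}\label{le:ineq}
There is a constant $C$ with the following property. Let $W$ be any product of at most $k^2$ of the $M_c$, and write $\av f=\pE[Wf]$. Then:
\begin{enumerate}
\item[(a)] $\sum_s\av{M_{(i,s)}}=(\pi_i+o(1))\av1$ and $\sum_i\av{M_{(i,s)}}=(\pi_s+o(1))\av1$.
\item[(b)] If $c,c'$ are incompatible, then $\av{M_cM_{c'}}\le C\eta\av{M_c+M_{c'}}$.
\item[(c)] If $\rho$ is a symmetry and $c\notin\rho$, then $\av{M_c}\le C\av{M_cR_\rho}+C\eta\av{R_\rho}$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
$W$ is a nonnegative combination of monomials, so it suffices to treat one monomial. Part (a) follows from~\eqref{eq:sizes} and (C2).

Let $G^\pm_{us,vt}=A^\pm_{uv}Z_{us,vt}$. The entries of $Z$ are nonnegative, so (C3) gives
\begin{equation}\label{eq:sandwich}
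G^-\le B^+,\qquad B^-\le G^+
\end{equation}
entrywise. The adversary's graph plays no further role. For cells $c=(i,s)$, $c'=(j,t)$ and a matrix $Y$, put
\[
Y[c,c']=\frac1{n\log n}\sum_{u\in C_i}\sum_{v\in C_j}Y_{us,vt}.
\]
Let $(Y,\alpha)$ be one of $(G^-,a_{ij})$, $(G^+,b_{ij})$, $(B^-,a_{st})$, $(B^+,b_{st})$, with $\alpha<\infty$. We claim that
\begin{equation}\label{eq:mix}
\big|Y[c,c']-\alpha\av{M_cM_{c'}}\big|\le\eta\av{M_c+M_{c'}}.
\end{equation}
For $B^\pm$, evaluate the quadratic form in (C4) at $(\mathbf 1_{C_i},\pm\mathbf 1_{C_j})$. For $G^\pm$, use (C1) to write $Z$ as the Gram matrix of vectors $f_{us}$, where $\|f_{us}\|^2=\av{z_{us}}$. By~\eqref{eq:spec},
\[
\Big|\sum_{u\in C_i}\sum_{v\in C_j}(A^\pm_{uv}-\alpha p)\,f_{us}\cdot f_{vt}\Big|\le\lambda n\sqrt{\av{M_c}\av{M_{c'}}},
\]
which gives~\eqref{eq:mix}.

If $c,c'$ are incompatible, then $a_{ij}>b_{st}$ or $a_{st}>b_{ij}$. In the first case, $G^-\le B^+$ and~\eqref{eq:mix} give $(a_{ij}-b_{st})\av{M_cM_{c'}}\le2\eta\av{M_c+M_{c'}}$. The second case uses $B^-\le G^+$ in the same way. This proves (b).

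For (c), let $c=(i,s)$ and use the triple $(\rho,i,s)$. Multiply~\eqref{eq:T1} by $\av{z_{vs}}$, sum over $v\in C_i$, and use $\av{z_{vs}}=\sum_tZ_{vs,ut}$. Also sum (C5) over $v\in C_i$. The results are
\begin{align*}
\sum_{l\in L}w_l\sum_tG^{-e_l}[c,(l,t)]&\ge(\kappa+\epsilon)\av{M_c},\\
\sum_{l\in L}w_l\sum_jB^{e_l}[c,(j,\rho(l))]&\le\kappa\av{M_c}.
\end{align*}
Subtract the second from the first. The terms whose second cell is $(l,\rho(l))$ contribute
\[
w_l\,(G^{-e_l}-B^{e_l})[c,(l,\rho(l))]\le0,
\]
by~\eqref{eq:sandwich} and because $w_l$ has sign $e_l$. Every other term has a second cell $c'\notin\rho$ and a finite rate. By~\eqref{eq:mix}, its absolute value is $O(\av{M_cM_{c'}}+\eta\av{M_c+M_{c'}})$. Summing these bounds, using $\av{M_c}\le\av{R_\rho}$, and dividing by $\epsilon$ proves (c).
\end{IEEEproof}

Parts (a) and (b) play the role of partial recovery, and (c) that of local improvement: for a single labeling, (c) says that a small error fraction must be zero. The next lemma combines them for a pseudo-expectation. It is stated abstractly because Section~\ref{sec:col} uses it again.

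\begin{lemma}\label{le:round}
Fix a symmetric relation on cells, called compatibility, and a nonempty set $\mathcal R$ of permutations preserving $\pi$, such that:
\begin{enumerate}
\item[(i)] every coupling with compatible support is supported on a member of $\mathcal R$;
\item[(ii)] if $\rho\in\mathcal R$ and $c\notin\rho$, then $c$ is incompatible with some cell of $\rho$.
\end{enumerate}
Define $M_c$ and $R_\rho$ by~\eqref{eq:M} for some disjoint node sets $C_1,\ldots,C_k$. Suppose that a pseudo-expectation satisfies (a)--(c) of Lemma~\ref{le:ineq}, with $\mathcal R$ as the set of symmetries. Then, for large $n$, $X_{uv}=\mathbf 1\{i=j\}$ for all $u\in C_i$ and $v\in C_j$.
\end{lemma}

\begin{IEEEproof}
For a set $P$ of cells let $W_P=\prod_{c\in P}M_c$ and $F(P)=\pE[W_P]\ge0$. Call $P$ \emph{bad} if it is contained in no member of $\mathcal R$. Supersets of bad sets are bad. We show that $F$ vanishes on bad sets.

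By compactness there is $\delta>0$ with the following property for all $P$. If a matrix in $[0,1]^{k\times k}$ has row and column sums within $\delta$ of $\pi$ and total mass at most $\delta$ outside $P$, then $P$ contains the support of a coupling. Fix a constant $\Lambda>\max\{2k^2/\delta,\,4Ck^2\}$.

Let $P$ maximize $\Lambda^{|P|}F(P)$ among bad sets, and suppose that $F(P)>0$. Put $\bar M_c=\pE[W_PM_c]/F(P)$. By (a), the row and column sums of $\bar M$ are $\pi+o(1)$. By maximality,
\begin{equation}\label{eq:outside}
\bar M_c\le1/\Lambda\quad\text{for }c\notin P .
\end{equation}
If $c\in P$ is incompatible with itself, then (b) with $W=W_{P\setminus\{c\}}$ gives $\bar M_c\le2C\eta$. Hence the self-compatible cells of $P$ contain the support of a coupling.

\emph{$P$ contains two distinct incompatible cells.} Otherwise that coupling has compatible support, so $P$ contains some $\rho\in\mathcal R$ by (i). Being bad, $P$ also contains a cell outside $\rho$, which contradicts (ii).

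\emph{$P$ is a member of $\mathcal R$ plus one cell.} Let $c,c'\in P$ be distinct and incompatible. Part (b) with $W=W_{P\setminus\{c,c'\}}$ gives
\[
F(P)\le C\eta\big(F(P\setminus\{c\})+F(P\setminus\{c'\})\big).
\]
If both sets on the right were bad, the right side would be at most $2C\eta\Lambda F(P)<F(P)$. So we may assume $P\setminus\{c\}\subseteq\rho\in\mathcal R$, and then $c\notin\rho$. Since $P$ supports a coupling, it meets every row and column. If a cell $(l,\rho(l))$ were missing from $P$, then $c$ would lie in both row $l$ and column $\rho(l)$, contradicting $c\notin\rho$. Thus $P=\rho\cup\{c\}$.

\emph{The extra cell is impossible.} Write $c=(i,s)$ and $j=\rho^{-1}(s)\ne i$. The only cell of $P$ in row $j$ is $(j,s)$, so $\bar M_{(j,s)}\ge\pi_j-k/\Lambda-o(1)$ by~\eqref{eq:outside}. Column $s$ sums to $\pi_s+o(1)=\pi_j+o(1)$, and therefore $\bar M_c\le k/\Lambda+o(1)$. Together with~\eqref{eq:outside}, this gives $\pE[W_PR_\rho]\le(2k^2/\Lambda)F(P)$. Now (c) with $W=W_\rho$ yields
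\[
F(P)\le C\,\pE[W_PR_\rho]+C\eta\sum_{c''\notin\rho}F(\rho\cup\{c''\})\le\Big(\frac{2Ck^2}{\Lambda}+Ck^2\eta\Big)F(P).
\]
The last step holds because each $\rho\cup\{c''\}$ is bad and has the same size as $P$. The factor in parentheses is less than one, a contradiction.

So $F$ vanishes on bad sets, including $\{(i,s),(i,t)\}$ for $s\ne t$ and $\{(i,s),(j,s)\}$ for $i\ne j$. Monomials have nonnegative values. Hence $\pE[z_{us}z_{vt}]=0$ for $u,v\in C_i$ and $s\neq t$, so $X_{uv}=1$. Likewise $X_{uv}=0$ for $u\in C_i$ and $v\in C_j$ with $i\ne j$.
\end{IEEEproof}

Apply Lemma~\ref{le:round} with $\mathcal R$ the set of symmetries. Condition (i) is identifiability. If (ii) failed for $\rho$ and $(i,s)$, this triple would have $\mu_l=\nu_l$ for all $l$, so $D=0$. The theorem follows.
\end{IEEEproof}

\begin{remark}\label{re:num}
Exact arithmetic is not needed. All variables lie in $[0,1]$. In polynomial time, the ellipsoid method~\cite{GLS} either finds a point violating the constraints by at most $2^{-n}$ or correctly reports infeasibility. At such a point the inequalities above hold with additive error $2^{-n}n^{O(k^2)}$. This error is $o(F(P))$ if the maximum in Lemma~\ref{le:round} exceeds $2^{-n/2}$, so the same contradiction results. Thus every entry of $X$ is within $o(1)$ of its correct value, and rounding recovers the partition.
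\end{remark}

\section{No Adversary and the Monotone Adversary}

For a rate matrix $Q$, the threshold of the SBM is $D_{\mathrm{CH}}=1$~\cite{AS}, where
\[
D_{\mathrm{CH}}=\min_{i\ne j}\max_{\theta\in[0,1]}\sum_l\pi_l\,g_\theta(Q_{il},Q_{jl}).
\]

\begin{corollary}\label{cor:sbm}
In the SBM with $D_{\mathrm{CH}}>1$, the program in Table~\ref{tab:sdp} achieves exact recovery.
\end{corollary}
\begin{IEEEproof}
Here every symmetry preserves $Q$, so $D=D_{\mathrm{CH}}$, and the rows of $Q$ are distinct. Suppose a coupling with compatible support uses $(i,s)$ and $(i,s')$. For each $t$ it uses some cell $(j,t)$, so $Q_{st}=Q_{ij}=Q_{s't}$. Hence $s=s'$. Each row thus has one cell of the support, and every column is met, so the model is identifiable.
\end{IEEEproof}

Theorems~\ref{th:conv} and~\ref{th:ach} cover the monotone adversary for every $Q$. When $Q$ is strongly assortative, identifiability is automatic.

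\begin{corollary}\label{cor:mono}
Suppose $\min_iQ_{ii}>\max_{i\ne j}Q_{ij}$. Against the monotone adversary, exact recovery is achievable in polynomial time if $D>1$ and impossible if $D<1$, where
\begin{equation}\label{eq:mono}
D=\min_{\rho}\min_{i\ne j}\max_{\theta\in[0,1]}\Big[\pi_i\,g_\theta\big(Q_{ii},Q_{\rho(i)\rho(j)}\big)+\pi_j\,g_\theta\big(Q_{ij},Q_{\rho(j)\rho(j)}\big)\Big]
\end{equation}
and $\rho$ ranges over all permutations preserving $\pi$.
\end{corollary}
\begin{IEEEproof}
Distinct cells in a common row or column are incompatible, and all other pairs are compatible. So the model is identifiable, and every permutation preserving $\pi$ is a symmetry. For the triple $(\rho,i,\rho(j))$ and $l\notin\{i,j\}$, both intervals contain $0$. The indices $l=i$ and $l=j$ give the two terms of~\eqref{eq:mono}.
\end{IEEEproof}

For planted partitions, \eqref{eq:mono} equals $D_{\mathrm{CH}}$, in agreement with~\cite{PW}. It also equals $D_{\mathrm{CH}}$ when $k=2$ and $\pi_1\ne\pi_2$. When $k=2$ and $\pi_1=\pi_2$, the transposition is available, and
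\[
D=\tfrac12\Big(\sqrt{\min\{Q_{11},Q_{22}\}}-\sqrt{Q_{12}}\Big)^2 .
\]
This is strictly less than $D_{\mathrm{CH}}$ if $Q_{11}\ne Q_{22}$, as the choice $\theta=\frac12$ shows. For such models, no estimator that withstands monotone edits can attain the threshold of the SBM.

\section{Semirandom Coloring}\label{sec:col}

Fix $k\ge3$, and let $C_1,\ldots,C_k$ be a partition satisfying~\eqref{eq:sizes} with $\pi$ uniform. The graph $A^-$ joins nodes of different classes independently with probability $\alpha p$. The adversary then adds any edges between different classes. The task is to find some proper $k$-coloring of the resulting graph $A$.

In the notation of Section~\ref{sec:model}, $I_{ii}=\{0\}$ and $I_{ij}=[\alpha,\infty]$, which gives $D=\alpha/k$. The bound $\alpha>k$ of~\cite{FK} is therefore the threshold for recovering the planted coloring. Finding some coloring turns out to require only half as many random edges.

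\subsection{Necessary Conditions}

Coja-Oghlan~\cite{CO} proved the following for classes of equal size. If $\alpha<k/2$, no polynomial-time algorithm finds a $k$-coloring w.h.p.\ against every adversary, unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

\subsection{Sufficient Conditions}

\begin{theorem}\label{th:col}
If $\alpha>k/2$, a polynomial-time algorithm finds a proper $k$-coloring of $A$ w.h.p., simultaneously for all choices of the adversary.
\end{theorem}

\begin{IEEEproof}
We recover a core of well-connected nodes exactly, in the manner of~\cite{AK}, and show that it leaves at most two colors for each node.

\begin{lemma}\label{le:core}
There is $\epsilon>0$ such that w.h.p.\ there are sets $K_i\subseteq C_i$ with the following properties in $A^-$:
\begin{enumerate}
\item[1)] At most $\sqrt n$ nodes lie outside $\bigcup_iK_i$.
\item[2)] For $j\ne i$, each node of $K_i$ has at least $\epsilon\log n$ neighbors in $K_j$.
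\item[3)] Each node of $C_i$ has a neighbor in $K_j$ for all but at most one $j\ne i$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:core}.
\end{IEEEproof}

Assume these properties and~\eqref{eq:spec}. In Table~\ref{tab:sdp}, keep (C1) and (C2), and replace (C3)--(C5) by
\begin{equation}\label{eq:proper}
Z_{us,vs}=0\quad\text{for all }s\text{ and all edges }uv\text{ of }A .
\end{equation}
Evaluation at the planted coloring is feasible. Take any feasible point, and define $M_c$, $R_\rho$ and $G^-[c,c']$ with $K_i$ in place of $C_i$. Declare two cells incompatible exactly when they are distinct and lie in the same column. Let $\mathcal R$ contain all permutations. Conditions (i) and (ii) of Lemma~\ref{le:round} then hold, and it remains to check (a)--(c).

Part (a) follows from~\eqref{eq:sizes}, (C2) and property 1. Submatrices inherit~\eqref{eq:spec}, so~\eqref{eq:mix} still holds for $G^-$. For $i\ne j$, \eqref{eq:proper} gives $G^-[(i,s),(j,s)]=0$, and~\eqref{eq:mix} then gives (b). For (c), let $c=(i,s)\notin\rho$ and $j=\rho^{-1}(s)$. By property 2,
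\[
\epsilon\av{M_c}\le\sum_tG^-[c,(j,t)]=\sum_{t\ne s}G^-[c,(j,t)].
\]
The cells $(j,t)$ with $t\ne s$ lie outside $\rho$, so~\eqref{eq:mix} gives (c). By Lemma~\ref{le:round}, every feasible point has $X_{uv}=1$ for all $u,v\in K_i$.

The algorithm solves the program once for each pair $u,v$, with the added constraint $X_{uv}=0$. It \emph{links} $u$ and $v$ if infeasibility is reported. Nodes of different classes are never linked, since the planted coloring is feasible. Nodes of the same $K_i$ are always linked, by the previous paragraph and Remark~\ref{re:num}. By property 1, the graph of links has exactly $k$ components with more than $n/(2k)$ nodes. After renaming, they satisfy $K_i\subseteq S_i\subseteq C_i$.

Give each node $v$ the list of colors $i$ for which $v$ has no neighbor in $S_i$ in the graph $A$. This list contains the planted color of $v$, and it has at most two members by property 3. Coloring from lists of size at most two is an instance of 2-SAT~\cite{Edwards}. The planted coloring satisfies this instance, so a solution is found in polynomial time.
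\end{IEEEproof}

Larger edge probabilities are also covered, since surplus random edges can be attributed to the adversary.

\appendices

\section{Proof of Lemma~\ref{le:profile}}\label{app:profile}

Let $\theta$ maximize the smooth function $\phi(\theta)=\sum_l\pi_lg_\theta(\mu_l,\nu_l)$ on $[0,1]$. Put $\omega_l=\mu_l^\theta\nu_l^{1-\theta}$ and $d_l=\lfloor\pi_l\omega_l\log n\rfloor$. Define
\[
\psi(\omega,\mu)=\mu-\omega+\omega\log(\omega/\mu),\qquad\psi(0,\mu)=\mu .
\]
Since $d_l=O(\log n)$, and $d_l=0$ when $\mu_l=0$, Stirling's formula gives
\[
\Prob\big(\mathrm{Bin}(n_l,\mu_lp)=d_l\big)=n^{-\pi_l\psi(\omega_l,\mu_l)+o(1)},
\]
and similarly for $\nu_l$. Differentiating $\phi$ shows that
\[
\sum_l\pi_l\psi(\omega_l,\mu_l)=\phi(\theta)+(1-\theta)\phi'(\theta),\qquad
\sum_l\pi_l\psi(\omega_l,\nu_l)=\phi(\theta)-\theta\phi'(\theta).
\]
At a maximizer on $[0,1]$, including an endpoint, $(1-\theta)\phi'(\theta)\le0$ and $\theta\phi'(\theta)\ge0$. Both sums are therefore at most $\phi(\theta)=D_\tau$.

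\section{Proof of Lemma~\ref{le:test}}\label{app:test}

Condition on labels satisfying~\eqref{eq:sizes}. If $e_l=+$, then $\mu_l=a_{il}$ and $\nu_l=b_{s\rho(l)}<\infty$. If $e_l=-$, then $\mu_l=b_{il}<\infty$ and $\nu_l=a_{s\rho(l)}$. Hence, for a fixed node, the counts in~\eqref{eq:T1} are independent binomials with means $(\pi_l\mu_l+o(1))\log n$. Those in~\eqref{eq:T2} are independent binomials with means $(\pi_l\nu_l+o(1))\log n$, because $\pi_{\rho(l)}=\pi_l$.

With $\phi$ as in Appendix~\ref{app:profile}, choose $\theta\in(0,1)$ such that $\phi(\theta)>1$. Let $w_l$ be $\log(\mu_l/\nu_l)$ truncated to $[-T,T]$, and put
\[
F_1=\sum_{l\in L}\pi_l\mu_l\big(1-e^{-(1-\theta)w_l}\big),\qquad
F_2=\sum_{l\in L}\pi_l\nu_l\big(1-e^{\theta w_l}\big).
\]
As $T\to\infty$, the quantity $\Gamma=\theta F_1+(1-\theta)F_2$ tends to $\phi(\theta)$. Fix $T$ with $\Gamma>1$, and set $\kappa=F_1-F_2$ and $\epsilon=(\Gamma-1)/2$.

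A binomial variable $Y$ satisfies $\mathbb Ee^{yY}\le\exp\big((e^y-1)\mathbb EY\big)$ for all real $y$. Chernoff's bound with parameter $1-\theta$ shows that a given node violates~\eqref{eq:T1} with probability at most
\[
n^{(1-\theta)(\kappa+\epsilon)-F_1+o(1)}\le n^{-\Gamma+\epsilon+o(1)}.
\]
With parameter $\theta$, it shows that a given node violates~\eqref{eq:T2} with probability at most
\[
n^{-\theta\kappa-F_2+o(1)}=n^{-\Gamma+o(1)}.
\]
Both bounds are $o(1/n)$, and a union bound over the nodes finishes the proof.

\section{Proof of Lemma~\ref{le:core}}\label{app:core}

Let $N=(1/k+o(1))n$ and $2\epsilon<\alpha/k$. Chernoff's bound gives
\[
\Prob\big(\mathrm{Bin}(N,\alpha p)\le2\epsilon\log n\big)\le n^{-\psi(2\epsilon,\alpha/k)+o(1)}.
\]
As $\epsilon\to0$, the exponent $\psi(2\epsilon,\alpha/k)$ tends to $\alpha/k>\frac12$. Fix $\epsilon$ and $\gamma>\frac12$ so that this probability is at most $n^{-\gamma}$ for large $n$.

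Call $v\in C_i$ \emph{poor toward} $j\ne i$ if it has at most $2\epsilon\log n$ neighbors in $C_j$. Call it \emph{poor} if this holds for some $j$. Let $K_i$ be the set of nodes of $C_i$ that are not poor. The expected number of poor nodes is at most $kn^{1-\gamma}=o(\sqrt n)$, which gives property 1. The expected number of nodes that are poor toward two classes is at most $k^2n^{1-2\gamma}=o(1)$.

Suppose that $v$ has two poor neighbors $u$ and $u'$. Both remain poor when the edges within $\{v,u,u'\}$ are ignored. These two events and the edges $vu$ and $vu'$ depend on disjoint sets of pairs. The expected number of such configurations is therefore at most
\[
n^3(\alpha p)^2(kn^{-\gamma})^2=O(n^{1-2\gamma}\log^2n)=o(1).
\]
So w.h.p.\ every node has at most one poor neighbor. A node that is not poor toward $j$ then has at least $2\epsilon\log n-1\ge\epsilon\log n$ neighbors in $K_j$. Properties 2 and 3 follow.

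\end{document}
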